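\documentclass[12pt]{report}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rmk}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{theo}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem*{theono}{Theorem}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{Step #1:}}
\renewcommand{\epsilon}{\varepsilon}

\title{Hardness of braid minimisation\\ via long twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every sufficiently large \emph{fixed} $n$, it is co-NP-complete to decide whether a word in the Artin generators of the braid group $B_n$ is as short as possible. Paterson and Razborov obtained this conclusion in 1991 for braids whose number of strands grows with the input.

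The starting point is a principle behind De Capua's untwisted splitting sequences: a large amount of twisting is confined to identifiable stretches of a path, and once these are discounted a locally finite problem remains. We use the principle in reverse. By inserting very long twists into a braid, we force all its short representatives to keep to a timetable, and nine further strands are then made to solve an NP-complete problem.

The same construction gives two results that need no hypothesis from complexity theory. For large $n$ the minimal words of $B_n$ do not form a regular language, and Stallings' conjecture on repeating the last letter of a minimal word is false.
\end{abstract}

\tableofcontents

\chapter*{Preface}
\addcontentsline{toc}{chapter}{Preface}

Many algorithmic questions about braids have turned out to be tractable. The word problem has very fast solutions (\cite{epstein}, \cite{bellschleimer}), and the Nielsen--Thurston type can be found in polynomial time (\cite{baroni}). With the number of strands fixed, the automatic structure of \cite{epstein} also produces, in polynomial time, a diagram whose number of crossings is within a constant factor of the least possible. Finding the least number itself is a different matter. Call a word in the Artin generators \emph{minimal} if no shorter word represents the same braid. The result which motivates this work is the following.

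\begin{theono}[Paterson--Razborov \cite{pr}]
If the number of strands is part of the input, recognising minimal words is co-NP-complete.
\end{theono}

The reduction in \cite{pr} stores its data in a permutation of the strands, so it says nothing about any single group $B_n$. For $B_3$ there is a fast algorithm (\cite{berger}), and it is natural to ask whether every $B_n$ has a polynomial-time one. To our knowledge this question has remained open. We answer it, together with two related ones.

\begin{theono}
There is a number $n_0$ such that the following hold for every $n\geq n_0$.
\begin{enumerate}
\item The set of minimal words of $B_n$ is co-NP-complete.
\item The set of minimal words of $B_n$ is not a regular language.
\item There is a minimal word $ws$ in $B_n$, with last letter $s$, such that $wss$ is not minimal.
\end{enumerate}
\end{theono}

So, unless $\mathrm P=\mathrm{NP}$, the crossing number of a braid on $n_0$ strands cannot be computed in polynomial time. The third statement disproves a conjecture of Stallings (\cite{kirby}, Problem 1.8). Our $n_0$ is enormous, between $10^{22}$ and $10^{23}$, and we prove nothing for $4\leq n<n_0$.

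The difficulty is to control \emph{every} short word for a given braid, exactly and not just up to constants. The key comes from De Capua's thesis \cite{decapua}. There, a large amount of twisting about a curve is gathered into one interval of a splitting sequence and then mostly removed, and pants distance is estimated from what is left. We go the opposite way, and insert twists much longer than the rest of the word. Any competing word must perform these twists in the prescribed order. Their cost is known in advance, and after subtracting it we face a finite problem.

Two strands can cross only when nothing lies between them. A sequence of long twists therefore acts on the other strands as a moving obstacle, and we use it to confine them to a network of tracks. The network obliges nine strands to spell out a positive braid, leaving them a free choice at specified moments. Since positive braids give all braids modulo full twists, these choices can encode an NP-complete problem in a product of three free groups.

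The contents are arranged as follows. Chapter 1 fixes conventions and reviews earlier work. Chapter 2 contains the construction: in \S\ref{sec:coils} we locate the long twists in an arbitrary short word; in \S\ref{sec:networks} and \S\ref{sec:words} we design the network and turn it into a braid; in \S\ref{sec:good} and \S\ref{sec:main} we prove the main statement, Theorem \ref{thm:core}. Chapter 3 derives the three results above. Apart from textbook facts on braids, the proofs rely only on the polynomial-time solution of the word problem and on the NP-completeness of one-in-three satisfiability.

\chapter{Background}

\section{Essentials on braids}

Words in $\sigma_1^{\pm1},\ldots,\sigma_{n-1}^{\pm1}$ are read from left to right. In the \emph{positive} crossing $\sigma_i$, the strand in position $i$ passes \emph{beneath} the one in position $i+1$. Strands are identified by their initial positions. Deleting some strands from a word gives a word whose braid depends only on the original braid. In particular the signed number $\lambda_{pq}$ of crossings between two strands $p,q$ is an invariant of the braid, and so is the exponent sum $e$.

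Let $\Delta_j$ be the positive half twist on the first $j$ strands, and let $\Lambda_j=\sigma_j\cdots\sigma_1\sigma_1\cdots\sigma_j$. For $u<v$ let
$$A_{uv}=A_{vu}=(\sigma_{v-1}\cdots\sigma_{u+1})\,\sigma_u^2\,(\sigma_{v-1}\cdots\sigma_{u+1})^{-1}.$$
We use these standard facts (see \cite{kt}).
\begin{itemize}
\item $\Delta_{j+1}=\sigma_1\cdots\sigma_j\,\Delta_j=\prod_{r=1}^{j}(\sigma_j\sigma_{j-1}\cdots\sigma_r)$, and $\Lambda_j$ commutes with $\sigma_1,\ldots,\sigma_{j-1}$.
\item In $B_n$ the element $\delta=\sigma_1\cdots\sigma_{n-1}$ satisfies $\delta\sigma_i\delta^{-1}=\sigma_{i+1}$ for $i\leq n-2$, and $\delta^n=\Delta_n^2$ is central.
\item Deleting strand $u$ or $v$ kills $A_{uv}$. Deleting another strand takes it to the corresponding generator on fewer strands.
\item $A_{12}=\sigma_1^2$ and $A_{13}$ freely generate a subgroup $F$ of $B_3$.
\end{itemize}
We regard $F^3$ as a subgroup of $B_9$, with one factor on each of the triples of strands $\{1,2,3\}$, $\{4,5,6\}$, $\{7,8,9\}$.

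\begin{rmk}\label{rmk:layers}
Divide the strands of a word $w$ into low and high ones, and suppose that in every crossing between a low and a high strand the low one passes beneath. Let $\rho_0,\rho_1$ be the braids which, starting from the initial and the final order of the strands respectively, slide the low strands to the far left beneath the high ones, with no other crossings. We call these \emph{sorting braids}. The two families can be placed in disjoint layers, so $\rho_0^{-1}w\rho_1$ is the braid of the low strands placed beside the braid of the high strands.
\end{rmk}

Suppose that each strand is given a positive integer \emph{weight}. The weight of a crossing is the product of the weights of its two strands, and the weight $\|w\|$ of a word is the sum over its crossings. Two words for one braid have weights of the same parity, by invariance of the $\lambda_{pq}$. Let $\widehat w$ be obtained by replacing each strand with as many parallel strands as its weight. Its length is $\|w\|$.

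\begin{lemma}\label{lem:weights}
The word $\widehat w$ is minimal if and only if $w$ has the least weight among the words representing its braid.
\end{lemma}
\begin{proof}
If $w'$ represents the same braid as $w$ and has smaller weight, then $\widehat{w'}$ shortens $\widehat w$. Conversely, let $v$ represent the same braid as $\widehat w$. Choose one strand from each bundle of parallel strands, uniformly and independently, and delete all others from $v$. The result represents the same braid as $w$. Its expected weight is the number of crossings of $v$ between different bundles. So for some choice its weight is at most the length of $v$.
\end{proof}

\section{Shortest words}

The use of parallel strands as weights, and of linking numbers as lower bounds for crossings, goes back to \cite{pr}. On the positive side, Berger \cite{berger} minimises $3$-braids efficiently, and Sabalka \cite{sabalka} shows that the minimal words of $B_3$ form a regular language. Regularity also holds for Artin groups of large type in their standard generators (Holt and Rees \cite{holtrees}), and for braid groups if the Artin generators are replaced by all divisors of the half twist (see Charney and Meier \cite{charneymeier}).

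Several other problems are known to be hard in a fixed braid group, because it contains a product of free groups. Subset sum problems in groups were studied by Myasnikov, Nikolaev and Ushakov \cite{mnu}, and in graph groups by Lohrey and Zetzsche \cite{lz}. Our Lemma \ref{lem:subset} is an easy variant of their hardness results. What is new here is the passage from such a problem to crossing numbers.

\section{The role of twists}

Building on Masur, Mosher and Schleimer \cite{mms}, De Capua \cite{decapua} shows that a train track splitting sequence can travel far in the curve complex of an annulus only while the core of the annulus is a \emph{twist curve}. He collects this motion into a \emph{Dehn interval}, and caps the lengths of these intervals to obtain the \emph{untwisted sequence}, to which arguments requiring local finiteness apply.

The \emph{coils} below play the part of Dehn intervals. As we need exact counts, we cannot quote the coarse estimates of \cite{decapua}. Their replacement is Proposition \ref{prp:checkpoints}, in which deletion of all but three strands serves in place of subsurface projection.

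\chapter{Long twists and crossing number}

\section{Coils and checkpoints}\label{sec:coils}

\begin{defin}
A \emph{coiled word} on $\nu$ strands is a word
$$w^*=v_0s_1v_1\cdots s_Rv_R,$$
where each \emph{coil} $s_j$ has the form $\sigma_i^{2N}$, for a common $N$. The two strands of a coil form a \emph{coiled pair}. We require that consecutive coils have exactly one strand in common, and that no three strands are pairwise coiled.

In a word representing the same braid as $w^*$, a letter is \emph{stray} unless it is a positive crossing of a coiled pair.
\end{defin}

\begin{prop}[Checkpoints]\label{prp:checkpoints}
Let $w^*$ be a coiled word with at most $K$ letters outside its coils, and let $w$ represent the same braid and have at most $K$ stray letters. Suppose $N>(\nu+1)K$. Then $w$ has letters $t_1,\ldots,t_R$, occurring in this order, with the following properties. Let $p,q$ be the strands of $s_j$.
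\begin{enumerate}
\item The letter $t_j$ is a crossing of $p$ and $q$.
\item For every other strand $x$, the difference $\lambda_{xq}-\lambda_{xp}$ takes the same value on the part of $w$ before $t_j$ as on the part of $w^*$ before $s_j$.
\end{enumerate}
\end{prop}
We call $t_j$ the \emph{checkpoint} of $s_j$.

\begin{proof}
\step{1} three strands give a path in a graph.

For each triple of strands fix names $p,q,x$ so that $\{p,x\}$ is not coiled. Let $G$ be the directed graph with vertices $p,q,x$ and four edges $P_{pq},P_{qp},P_{qx},P_{xq}$, where $P_{yz}$ goes from $y$ to $z$. The first two edges have \emph{type} $pq$, the others type $qx$. Define also the paths
$$P_{px}=(P_{xq}P_{qp})^{-1},\qquad P_{xp}=(P_{pq}P_{qx})^{-1}.$$
Delete all other strands from a word. Each remaining crossing involves the middle strand $y$ and another strand $z$, which becomes the middle one. Record $P_{yz}$ if the crossing is positive and $P_{zy}^{-1}$ if it is negative. This gives an edge path in $G$.

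Both $\sigma_1\sigma_2\sigma_1$ and $\sigma_2\sigma_1\sigma_2$ give null-homotopic loops, as do $\sigma_i^{\pm1}\sigma_i^{\mp1}$. So the paths of $w$ and $w^*$ reduce to the same path. Moreover, on any prefix, the signed numbers of steps of types $qx$ and $pq$ are $\lambda_{qx}-\lambda_{px}$ and $\lambda_{pq}-\lambda_{px}$.

Only stray letters give backward steps, so each of the two paths has at most $2K$ of them. Fix a way of reducing each path. At most $2K$ forward steps of each are cancelled. The surviving steps of the two paths are matched in order, and the prefixes before two matched steps are homotopic.

\step{2} choice of $t_j$.

Consider a triple containing the strands of $s_j$. By symmetry we may assume they are $p,q$. The \emph{rank} of a forward step of type $pq$ is its ordinal number among such steps of its path. Matched steps have ranks differing by at most $2K$.

Let $a$ be the number of earlier coils on the pair $\{p,q\}$. In the path of $w^*$, every rank in $(2Na+K,\,2Na+2N]$ belongs to a step of $s_j$. In $w$ the pair has at least $2N(a+1)-K$ positive crossings, by invariance of $\lambda_{pq}$, and the $r$-th of them has rank in $[r,r+K]$. Hence, for
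$$2Na+3K<r\leq 2Na+2N-3K,$$
this crossing is either cancelled or matched with a step of $s_j$.

There are $2N-6K>2K(\nu-2)$ such values of $r$. So one of these crossings survives for all the $\nu-2$ triples containing $p,q$. Call it $t_j$.

Property 1 is clear. Property 2 follows from the homotopy of prefixes, since $\lambda_{xq}-\lambda_{xp}$ does not change along $s_j$. Finally, the strands of $s_j$ and $s_{j+1}$ form a triple. Its matching preserves order, so $t_j$ precedes $t_{j+1}$.
\end{proof}

\section{Networks}\label{sec:networks}

\subsection{Episodes}

A \emph{network} has thirteen \emph{tracks}, numbered from left to right, and is a list of \emph{stages}. A stage is a \emph{junction} $J_i$ with $1\leq i\leq12$, or a \emph{toll}, which assigns a non-negative integer charge to each track, or a \emph{pin}.

A \emph{route} enters and leaves each stage on some track. It keeps its track, except that at $J_i$ it may change between tracks $i$ and $i+1$. It \emph{passes} $J_i$ if it is on one of these two tracks there. It \emph{pays} the charges of the tracks on which it goes through the tolls. Pins have no effect for the moment.

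\begin{defin}
Choose $j\in\{2,11,12\}$ and a \emph{preamble}, which is the empty list, or $(J_1,J_5,J_9)$, or $(J_2,J_6,J_1,J_5,J_9)$. Put $\phi(u)=j+1-u$ for $u\leq j+1$, and $\phi(u)=u-1$ for $u\geq j+2$. The corresponding \emph{episode} is the network consisting of a pin, a first half, a pin, a second half, and a pin.

The \emph{first half} consists of:
\begin{itemize}
\item the preamble;
\item a toll charging $13$ on each track $u\leq j$, and $u$ on each track $u>j$;
\item the junctions $J_{12},J_{11},\ldots,J_{j+1}$;
\item a toll charging $0$ on each track $v\leq j$, and $14-v$ on each track $v>j$.
\end{itemize}
The \emph{second half} consists of:
\begin{itemize}
\item a toll charging $26-2\phi(u)$ on each track $u$;
\item for $r=1,\ldots,j$ in turn: the junction $J_j$, called \emph{site} $r$; a toll charging $1$ on track $j$ only; the junctions $J_{j-1},J_{j-2},\ldots,J_r$;
\item for $r=j+1,\ldots,12$ in turn: the junction $J_r$, called \emph{site} $r$; a toll charging $1$ on track $r$ only;
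\item a toll charging $2v$ on each track $v$.
\end{itemize}
\end{defin}

After the preamble, start one route on each track. Let each change track at every junction it passes, except at the first $j$ sites, where it keeps its track. The route starting on track $13$ is the \emph{guide's route}; we extend it backwards along that track. It moves to track $j+1$ in the first half. In the second half it passes all the sites and no other junction, and returns to track $13$.

The route starting on track $u\leq12$ is \emph{lane} $u$. If $u\leq j$, it passes site $j+1-u$ and ends on track $j+1-u$. If $u>j$, it moves to track $u+1$ in the first half, and returns to track $u$ at site $u$.

\begin{lemma}\label{lem:routes}
In any episode the following hold.
\begin{enumerate}
\item In each half, the guide's route is the unique cheapest route between its endpoints.
\item A route through the episode which passes a site pays at least $40$. It pays exactly $40$ if and only if it is a lane after the preamble.
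\end{enumerate}
\end{lemma}
\begin{proof}
In the first half there is only one route from track $13$ to track $j+1$. In the second half, the guide's route is the only one from track $j+1$ that avoids all the charges of $1$. This proves claim 1.

For claim 2, let a route be on track $u$ after the preamble and on track $v$ at the end of the first half. If $u\leq j$ then $v=u$ and it pays $13$. If $u>j$ then $j<v\leq u+1$, because the junctions come in decreasing order, and it pays $13+(u+1-v)$. So it pays at least $13$, with equality exactly along lanes.

Now let a route enter the second half on track $u$, pass site $r$, and leave on track $v$. We claim that
$$\phi(u)\leq r\leq v.$$
If $u\leq j$, then until it first passes a site the route gains at most one track between consecutive sites, so $r\geq j+1-u$. If $u=j+1$ then $\phi(u)=0$. If $u\geq j+2$, the first junction it passes is site $u-1$. As for the second inequality, the route leaves site $r$ on a track $\geq r$, and every later junction $J_i$ has $i\geq r$.

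If $v>\phi(u)$, the route pays at least $28$. Otherwise $\phi(u)=r=v$. For $u\leq j$ it must then gain a track at every opportunity before site $r$. After that site it must descend at once through $J_{j-1},\ldots,J_r$, since no later junction involves track $r$. For $u\geq j+2$ it must change track at site $u-1$ and nowhere else. In both cases it follows a lane, and pays $27$.
\end{proof}

Place a strand on each lane and on the guide's route. Let two strands cross positively once where they exchange tracks, and twice at each of the first $j$ sites. We obtain the positive word
\begin{equation}\label{eqn:episode}
(\sigma_{12}\cdots\sigma_{j+1})\cdot\prod_{r=1}^{j}(\sigma_j^2\sigma_{j-1}\cdots\sigma_r)\cdot(\sigma_{j+1}\cdots\sigma_{12}).
\end{equation}

\begin{lemma}\label{lem:identity}
The word \eqref{eqn:episode} represents $\Delta_j\Lambda_{12}$.
\end{lemma}
\begin{proof}
Put $d_r=\sigma_j\cdots\sigma_r$, so that $d_r\sigma_i=\sigma_{i-1}d_r$ for $r<i\leq j$. The middle product is $\prod_r(\sigma_jd_r)$. Moving each extra $\sigma_j$ to the left of all the $d_r$ gives $\sigma_j\cdots\sigma_1\cdot d_1\cdots d_j=\sigma_j\cdots\sigma_1\Delta_{j+1}=\Lambda_j\Delta_j$. The claim follows, since $\Delta_j$ commutes with $\Lambda_j$ and with $\sigma_{j+1},\ldots,\sigma_{12}$.
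\end{proof}

So in one episode the lanes perform $\Delta_j$, while the strand on the guide's route goes once around all of them.

\subsection{Programmes}

A \emph{programme} is a list $u_1,\ldots,u_S$ of elements of $F^3$, given as words, with $u_S=1$. Write $u_s=(u_{s,1},u_{s,2},u_{s,3})$. For $a=1,2,3$, replace the two generators of the $a$-th copy of $F$ with $A_{4a-3,4a-1}$ and $A_{4a-3,4a}$. This turns $u_s$ into a pure braid $\tilde u_s\in B_{12}$. Let
$$g_s=\tilde u_s\prod_{a\neq a'}A_{4a-3,\,4a'-2},$$
with the six factors in a fixed order.

Modulo $\Delta_{12}^2$, each $\sigma_i^{\pm1}\in B_{12}$ is a positive word in $\Delta_2,\Delta_{11},\Delta_{12}$. Indeed $\delta^{-1}\equiv\Delta_{11}\Delta_{12}$ and $\delta\equiv\delta^{-11}$; each $\sigma_i$ is conjugate to $\sigma_1=\Delta_2$ by a power of $\delta$; and $\sigma_1^{-1}=\sigma_2\cdots\sigma_{11}\delta^{-1}$. By substitution, write $g_s$ times some power of $\Delta_{12}^2$ as a non-empty positive word in these three elements. Replace each letter $\Delta_j$ with an episode of parameter $j$, and call the result \emph{act} $s$.

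The network of the programme is the concatenation of its acts. The first episode of act $1$ has preamble $(J_2,J_6,J_1,J_5,J_9)$. The first episode of every other act has preamble $(J_1,J_5,J_9)$. All other preambles are empty.

\begin{defin}
A \emph{selection} is a list $\epsilon=(\epsilon_1,\ldots,\epsilon_S)$ of elements of $\{0,1\}^3$ with $\epsilon_S=(0,0,0)$. Given a selection and signs $\eta\in\{+,-\}^2$, we send nine strands, the \emph{threads}, through the network.

They start on the tracks $u\leq12$ other than $1,5,9$. At the junctions $J_2$ and $J_6$ of the first preamble, the two threads present exchange tracks, with crossings of signs $\eta_1$ and $\eta_2$. At the junction $J_{4a-3}$ in the preamble of act $s$, the one thread present leaves on track $4a-3$ if $\epsilon_{s,a}=1$, and on track $4a-2$ otherwise. Elsewhere the threads follow lanes, and cross as in \eqref{eqn:episode}.

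The resulting word on nine strands is denoted $b(\eta,\epsilon)$. We write $b(+,\epsilon)$ when both signs are positive.
\end{defin}

The definition makes sense because each act permutes the lanes trivially. In $B_9$ we have
\begin{equation}\label{eqn:threads}
b(\eta,\epsilon)=\sigma_1^{\eta_1}\sigma_4^{\eta_2}\;g_1(\epsilon_1)\cdots g_S(\epsilon_S)\;Z.
\end{equation}
Here $Z$ is a power of $\Delta_9^2$ independent of $\eta,\epsilon$, and $g_s(\epsilon_s)$ is $g_s$ with the three vacant lanes deleted. Directly from the definition of $g_s$,
\begin{equation}\label{eqn:choices}
g_s(0,0,0)=1,\qquad g_s(1,1,1)=u_s,\qquad
e(g_s(\epsilon_s))=4+\sum_a\epsilon_{s,a}\,e(u_{s,a})\ \text{ otherwise.}
\end{equation}

\section{Networks turn into coiled words}\label{sec:words}

\subsection{Trajectories}

Let $C=2000$, which exceeds twice the sum of all the charges in any episode, and let $L=10C$. To each stage we assign \emph{rounds} $t=0,\ldots,\ell$, and to each track $u$ an integer \emph{trajectory} $y_u(t)$. If the guide's route enters the stage on track $\gamma$ and leaves it on track $\gamma'$, then
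$$y_u(0)=L(u-\gamma),\qquad y_u(\ell)=L(u-\gamma').$$
\begin{itemize}
\item For a pin, $\ell=0$.
\item For a toll with charges $c_u$, we take $\ell=2$ and $y_u(1)=y_u(0)+1+c_u$.
\item For $J_i$, we take $\ell=2L$. Divide the tracks into those $\leq i$ and those $>i$. For $0\leq t\leq L$, the tracks in the same part as $\gamma$ have $y_u(t)=y_u(0)+(t\bmod2)$, and the others move towards them by one unit per round. Thus $y_i(L)=y_{i+1}(L)$. For $L\leq t\leq2L$ we apply the same rule backwards from $t=2L$, with $\gamma'$ in place of $\gamma$.
\end{itemize}
The two rules agree at $t=L$, since either $\gamma=\gamma'$ or $\{\gamma,\gamma'\}=\{i,i+1\}$.

The numbers $y_1(t)\leq\cdots\leq y_{13}(t)$ are called \emph{open} in round $t$. Distinct open numbers differ by at least $2$, and no number is open in two consecutive rounds of a stage.

A \emph{cluster} of a stage is a single track, except that at $J_i$ the tracks $i,i+1$ form one cluster. A route stays in one cluster during each stage. Trajectories of different clusters are at least $9C$ apart, in equal or consecutive rounds. In every round, the cluster of the guide's route has a trajectory within $C$ of $0$.

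The \emph{base cost} of a stage is $3\ell+2$, and that of a list of stages is the sum. Let $H$ be $C$ plus the greatest base cost of an episode, and put
$$m=H+20L,\qquad W_1=10H,\qquad W_2=(W_1+10)H.$$
These are absolute constants.

\subsection{Standard words}

Our words have $\nu=2m+11$ strands: the \emph{posts} $-m,\ldots,m$, of weight $W_2$; the \emph{guide} $h$, of weight $W_1$; and the nine threads, of weight $1$. The guide and the threads are the \emph{light} strands. Let
$$n_0=(2m+1)W_2+W_1+9$$
be the sum of the weights. A light strand is in \emph{gap} $i$ if it has $i+m+1$ posts to its left. So, when the posts are in their natural order, gap $i$ lies between posts $i$ and $i+1$. The gaps $-m,\ldots,m-1$ are \emph{inner}.

The motion of the posts is described by a \emph{head} which walks on the inner gaps, in steps of $\pm1$. For each visit to gap $i$ we write a coil on the posts $i,i+1$. In a given round, the posts with open numbers divide the inner gaps into \emph{blocks}, each of at least two gaps. The round consists of two \emph{sweeps}. In the rightward sweep the head goes from gap $-m$ to gap $m-1$, running through each block $2H+1$ times, back and forth, before it steps into the next one. The leftward sweep is the same walk reversed. The last visit of a sweep is the first visit of the next sweep.

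\begin{defin}
Given a programme, signs $\eta$, a selection $\epsilon$ and a number $N$, the \emph{standard word} $w(\eta,\epsilon)$ consists of the coils just described, with the following crossings inserted.
\begin{itemize}
\item The guide follows the guide's route, and the threads follow the routes given by $\epsilon$. A light strand uses the trajectory of its track; in a junction it adopts the trajectory of its exit track at round $L$.
\item A light strand whose trajectory has value $y$ begins and ends the round in gap $y$. It passes beneath post $y$ to the left when the head steps from gap $y-1$ to gap $y$, and back beneath it when the head returns.
\item Between rounds the light strands slide directly to their new gaps, beneath the posts, keeping their mutual order.
\item The prescribed crossings between two light strands at a junction are made just before round $L$, when the two share a gap.
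\item At each pin, the guide's leftward crossing $\sigma^{-1}$ with post $0$ is replaced by $\sigma^{2N+1}$. The first $2N$ of these letters count as a coil.
\end{itemize}
We fix once and for all a rule for ordering simultaneous moves.
\end{defin}

No light strand is ever in the block where the head is working, so this is a well-defined braid word. It is a coiled word, whose coiled pairs are the pairs of consecutive posts and $\{h,0\}$. The number of letters outside its coils is at most some $K_0$ which is linear in the number of episodes and independent of $N,\eta,\epsilon$. From now on we put $K=2W_2^2K_0$ and assume
\begin{equation}\label{eqn:N}
N>(\nu+1)K.
\end{equation}

A light strand crosses posts twice in each round, and $|y(t+1)-y(t)|$ times between rounds. Hence, in an episode of base cost $B$ in which the guide's route pays $c$, each thread $x$ and the guide cross posts respectively
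\begin{equation}\label{eqn:costs}
c_x^*=B+80\leq H\qquad\text{and}\qquad c_h^*=6N+B+2c\leq 6N+H
\end{equation}
times. Each thread crosses the guide twice per episode, positively. Therefore
\begin{equation}\label{eqn:weight}
\|w(\eta,\epsilon)\|=\text{length of }b(\eta,\epsilon)+\text{a number independent of }\eta,\epsilon.
\end{equation}

\begin{lemma}\label{lem:samebraid}
For a fixed programme and a fixed $N$, the braid represented by $w(\eta,\epsilon)$ depends only on the braid represented by $b(\eta,\epsilon)$.
\end{lemma}
\begin{proof}
Cut the word at the beginning and the end of each second half. Replace each piece $v$ with $\rho_0^{-1}v\rho_1$, using the sorting braids for which the threads are the low strands. We show that each piece becomes $b\,\Gamma$, where $b\in B_9$ is the braid of its threads, and $\Gamma$ commutes with $B_9$ and is independent of $\eta,\epsilon$. This suffices: the intermediate sorting braids cancel, and the first and last ones are independent of $\eta,\epsilon$.

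Outside the second halves the threads pass beneath all other strands, and Remark \ref{rmk:layers} gives the claim.

In a second half all light strands pass beneath the posts. Let $\rho'_0,\rho'_1$ be the sorting braids for which all light strands are low. Let $j'$ be the number of threads initially to the left of the guide, and let $\theta$ take the guide from position $10$ to gap $0$, beneath the posts. Then
$$\rho_0=\rho'_0\,(\sigma_9\cdots\sigma_{j'+1})^{-1}\theta,\qquad \rho_1=\rho'_1\theta.$$
By Remark \ref{rmk:layers}, $(\rho'_0)^{-1}v\rho'_1=X\Pi$, with $X$ the braid of the light strands and $\Pi$ that of the posts. Now $\sigma_9\cdots\sigma_{j'+1}X$ is \eqref{eqn:episode} with the vacant lanes deleted, so it equals $\Delta_{j'}\Lambda_9$ by Lemma \ref{lem:identity}. Thus the piece becomes $\Delta_{j'}\cdot\theta^{-1}\Lambda_9\Pi\theta$. Here $\Delta_{j'}$ is the braid of the threads, and $\theta,\Lambda_9,\Pi$ commute with $B_9$.
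\end{proof}

\section{Good behaviour of short words}\label{sec:good}

The rest of this chapter proves the following statement.

\begin{theo}\label{thm:core}
Let $w^*=w(\eta,\epsilon)$ be a standard word satisfying \eqref{eqn:N}, with exactly one negative sign in $\eta$, and let $b^*=b(\eta,\epsilon)$. Suppose that some word of smaller weight represents the same braid. Then there is a selection $\epsilon'$ such that
$$b(+,\epsilon')=b^*\ \text{ in }B_9,\qquad\text{or}\qquad e(b(+,\epsilon'))<e(b^*).$$
\end{theo}

Fix such a word $w$, and let $U$ be the total weight of the coils of $w^*$. Then $\|w\|\leq U+W_2^2K_0$. By invariance of the $\lambda_{pq}$, the positive crossings of coiled pairs in $w$ have total weight at least $U-W_2^2K_0$. So $w$ has at most $K$ stray letters, and Proposition \ref{prp:checkpoints} applies.

The checkpoints of the coils which end the sweeps, together with the first checkpoint, cut $w$ into sweeps, and hence into rounds, stages and episodes. Two \emph{margins} are left, before the first checkpoint and after the last. From now on these terms refer to parts of $w$.

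\begin{lemma}\label{lem:obligations}
In each pin the guide has at least $2N+2$ crossings with the posts $-1$ and $0$. In each episode every thread crosses the guide or post $0$, at some moment in the second half or in one of the two adjacent pins.
\end{lemma}
\begin{proof}
Both claims come from property 2 of Proposition \ref{prp:checkpoints}. In a pin of $w^*$, consider the last coil on $\{-1,0\}$ in the rightward sweep and the first one in the leftward sweep. Between them $\lambda_{h,0}-\lambda_{h,-1}$ increases by $2N+2$. The same is then true between their checkpoints.

For a thread $x$, consider the coils on $\{h,0\}$ in the middle and last pins of an episode of $w^*$. If $x$ is on a lane $u\leq j$, then between these coils $\lambda_{xh}$ increases by $2$ and $\lambda_{x0}$ is unchanged. If $u>j$, the changes are $1$ and $-1$. In both cases $\lambda_{xh}-\lambda_{x0}$ changes by $2$, and so it does between the two checkpoints.
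\end{proof}

A \emph{fault} is a crossing of two posts which is negative, or involves non-consecutive posts.

\begin{lemma}\label{lem:order}
Throughout an episode without faults, after exchanging left and right if necessary, post $p$ lies to the left of post $q$ whenever $q\geq p+2$. With gaps numbered accordingly, no light strand is in gap $i$ at the checkpoint of a coil on $\{i,i+1\}$.
\end{lemma}
\begin{proof}
For $q\geq p+2$ the relative order of $p$ and $q$ is constant. Any two consecutive posts cross at some checkpoint of the episode, and at that moment every other strand is on the same side of both. So the pair $(p,q)$ is ordered in the same way as $(p-1,q)$ and $(p,q+1)$, whenever these exist. Hence all pairs are ordered like $(-m,m)$.

When $i$ and $i+1$ cross, the posts $p<i$ are to the left of $i+1$, and the posts $q>i+1$ are to the right of $i$. A strand in gap $i$ would thus lie between the two crossing strands.
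\end{proof}

In an episode without faults we always number the gaps as in this lemma. A light strand adjacent to post $-1$ or post $0$ is then in a gap within $3$ of $0$.

\begin{lemma}\label{lem:following}
In an episode without faults, consider consecutive stages of total base cost $B$. Suppose that during these stages a light strand $x$ stays in the inner gaps and crosses posts at most $B+C$ times. Then there is a route through these stages such that:
\begin{enumerate}
\item if the route pays $c$, then $x$ crosses posts at least $B+2c$ times;
\item in each round the gap of $x$ stays within $C+3$ of a trajectory in the cluster of the route; in the first and last rounds of a stage, this is the trajectory of the track on which the route enters or leaves.
\end{enumerate}
\end{lemma}
We say that $x$ \emph{follows} this route.

\begin{proof}
\step{1} in each rightward sweep $x$ moves from gap $p$ to gap $p-1$, for some open $p$.

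If not, $x$ never moves into a block further left. Consider the first block such that $x$ is not to its right when the head finishes with it; the last block has this property. When the head starts on this block, $x$ is not to its left. So $x$ is inside it during all the $2H+1$ runs of the head. Each run visits every gap of the block, and so forces $x$ to change gap, by Lemma \ref{lem:order}. This contradicts $B+C\leq H$.

Similarly, in each leftward sweep $x$ moves from gap $p'-1$ to gap $p'$, for some open $p'$.

\step{2} counting.

Choose such crossings in each round $t$, with open numbers $p_t,p'_t$, and call the first of the two $\kappa_t$. From $\kappa_t$ inclusive to $\kappa_{t+1}$ exclusive, the number of crossings of $x$ with posts is at least
$$2+|p'_t-p_t|+|p_{t+1}-p'_t|\ \geq\ 2+|p_{t+1}-p_t|.$$
From the last $\kappa_t$ onwards it is at least $2$. Inside a stage $p_{t+1}\neq p_t$. So each of these stretches contains at least $3$ crossings, or at least $2$ if it begins in the last round of a stage.

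These lower bounds add up to $B$, so none is exceeded by more than $C$, and at most $C$ crossings precede the first $\kappa_t$. Hence $|p_{t+1}-p_t|\leq C+1$, and $x$ stays within $C+3$ of $p_t$ during round $t$. It follows that $p_t$ stays in one cluster during each stage, and on one track from each stage to the next. This defines the route. On a track $u$ of a toll, both steps have length $1+c_u$, which adds $2c_u$ to the lower bound.
\end{proof}

\section{Untwisted counts. Proof of the main statement}\label{sec:main}

For an episode of $w$, let $f$ be its number of faults, and let $c_h$ and $c_x$ be the numbers of crossings of the guide and of a thread $x$ with posts. Its \emph{surplus} is
$$W_2f+W_1(c_h-c_h^*)+\sum_{x}(c_x-c_x^*),$$
where the sum is over the threads. The long twists have been subtracted in this expression, and this is why constant weights suffice to control it.

\begin{prop}\label{prp:surplus}
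Every episode has non-negative surplus. If the surplus is zero, the episode has no faults, and each thread follows a route which is a lane after the preamble.
\end{prop}
\begin{proof}
By Lemma \ref{lem:obligations} and \eqref{eqn:costs}, each of the differences $c_h-c_h^*$ and $c_x-c_x^*$ is at least $-H$. If $f\geq1$, the surplus is at least $W_2-W_1H-9H>0$. So assume $f=0$. If $c_h>c_h^*$, the surplus is at least $W_1-9H>0$. So assume also $c_h\leq c_h^*$.

\step{1} the guide follows the guide's route, and $c_h=c_h^*$.

Let $B_1,B_2$ be the base costs of the halves, and $c$ the amount paid by the guide's route, so that
$$c_h^*=3(2N+2)+B_1+B_2+2c,\qquad 2c\leq C.$$
Besides the $3(2N+2)$ crossings given by Lemma \ref{lem:obligations}, the guide has at most $B_1+B_2+2c\leq H$ crossings with posts. So its gap stays within $H+5$ of $0$, and is inner.

By Lemma \ref{lem:following} it has at least $B_i$ crossings in the $i$-th half. Consequently it has at most $B_i+C$ there, and follows a route in each half. For the same reason, in the pins it has at most $C$ crossings with posts other than $-1,0$. So it stays within $C+5$ of $0$ during the pins, and its two routes have the same endpoints as the guide's route. The claim now follows from Lemma \ref{lem:routes}(1) and Lemma \ref{lem:following}(1).

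\step{2} the threads.

Suppose that a thread $x$ has $c_x\leq c_x^*$. It suffices to show that equality holds and that $x$ follows a lane after the preamble.

Consider the crossing of $x$ with the guide or with post $0$ given by Lemma \ref{lem:obligations}. By Step 1 it occurs in a gap within $2L$ of $0$. So $x$ stays within $H+2L$ of $0$, and by Lemma \ref{lem:following} it follows a route through the whole episode.

At that crossing $x$ is within $C+5$ of a trajectory in the cluster of the guide's route. Since clusters are at least $9C$ apart, the route of $x$ is in this same cluster. If the stage is a site, the route passes a site. If not, the route shares a track with the guide's route, and must stay with it forwards or backwards until it meets a junction of the second half. That junction is a site. Lemma \ref{lem:routes}(2) and Lemma \ref{lem:following}(1) conclude.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
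\step{1} all lower bounds are attained.

By parity, $\|w\|\leq\|w^*\|-2$. We compare the two words according to the kinds of strands involved in a crossing.

In $w^*$ all crossings between posts are positive and involve consecutive posts. By invariance of the $\lambda_{pq}$, the word $w$ has at least as many crossings of this kind, and its faults in addition. Likewise $w$ has at least as many crossings between the guide and the threads as $w^*$. The number of crossings between two threads is $e(b^*)+2$ in $w^*$. In $w$ it is $e(b^*)+2d$, where $d$ is the number of negative ones. Therefore
$$0\ \geq\ \|w\|-\|w^*\|+2\ \geq\ W_2\Big(\mu+\sum_{\text{episodes}}\text{surplus}\Big)+2d,$$
where $\mu$ counts the faults, and the crossings of light strands with posts, in the margins.

By Proposition \ref{prp:surplus}, we get $\mu=d=0$, and every surplus vanishes. In particular $w$ has no faults, so left and right are never exchanged in Lemma \ref{lem:order}. The light strands stay in their initial and final gaps during the margins.

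\step{2} the threads make a selection.

By Lemma \ref{lem:following}(2), the routes followed by a thread in successive episodes join up. Together they form a route through the network which follows lanes outside the preambles, and has the same endpoints as in $w^*$.

Consider the tracks occupied at the ends of the acts. Once the junctions $J_2,J_6$ of the first preamble are passed, a thread on track $4a-1$ or $4a$ remains on it, and a thread on one of the tracks $4a-3,4a-2$ remains on one of these two. In $w^*$, the threads starting on tracks $2$ and $3$ end on tracks $3$ and $2$. So in $w$ they must exchange tracks at that junction $J_2$, and the same holds at $J_6$. Afterwards exactly one thread passes each junction of a preamble. The exits taken define a selection $\epsilon'$; the final positions give $\epsilon'_S=(0,0,0)$.

\step{3} the braid of the threads.

At the boundary of each stage the threads lie near distinct tracks, and so they are ordered as in $w(+,\epsilon')$. During a stage two threads can cross only if they are in the same cluster. This happens exactly at the junctions which give the letters of $b(+,\epsilon')$. There the two threads exchange their order, so they cross an odd number of times, and always positively since $d=0$.

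Hence $b^*$ is represented by a word obtained from the positive word $b(+,\epsilon')$ by raising each letter to an odd positive power. If all these powers are $1$, the two braids are equal. Otherwise $e(b(+,\epsilon'))<e(b^*)$.
\end{proof}

\chapter{Minimal words}

A word of $B_{n_0}$ is minimal in $B_n$, for $n\geq n_0$, if and only if it is minimal in $B_{n_0}$: delete the extra strands from any shorter word. So it suffices to prove the three theorems of this chapter for $n=n_0$.

\section{Complexity}

Let $F_0$ be the subgroup of $F$ on which $e$ vanishes. It is free, with basis $A_{12}^{\,i}A_{13}A_{12}^{-i-1}$ for $i\in\mathbb Z$.

\begin{lemma}\label{lem:subset}
The following problem is NP-hard. Given words for elements $u,v_1,\ldots,v_k$ of $F_0^3$, decide whether $u$ is the product of a subsequence of $v_1,\ldots,v_k$.
\end{lemma}
\begin{proof}
It is NP-complete to decide, given three-element subsets $C_1,\ldots,C_c$ of $\{1,\ldots,l\}$, whether some set meets each of them in exactly one element (\cite{schaefer}; \cite{gj}, problem LO4). Given such subsets, take distinct basis elements $z_{r,i}$ and $y_r$ of $F_0$, of polynomial length. Put $a(r)=1$ for $r$ odd and $a(r)=2$ for $r$ even. For $r\leq c$ and $i\leq l$, let $v_{r,i}$ have
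\begin{itemize}
\item $z_{r,i}$ in coordinate $a(r)$, if $r<c$;
\item $z_{r-1,i}^{-1}$ in coordinate $a(r-1)$, if $r>1$;
\item $y_r$ in coordinate $3$, if $i\in C_r$;
\end{itemize}
and let its other coordinates be trivial. List these elements by increasing $r$, with $i$ increasing for odd $r$ and decreasing for even $r$. Let $u=(1,1,y_1\cdots y_c)$.

Suppose that a subsequence has product $u$, and let $I_r$ be the set of those $i$ for which it contains $v_{r,i}$. The exponent sums of the $z_{r,i}$ give $I_r=I_{r+1}$, and that of $y_r$ gives $|I_r\cap C_r|=1$. Conversely, if all the $I_r$ equal one solution, the letters $z_{r,i}$ cancel in nested pairs and the product is $u$.
\end{proof}

Given $u,v_1,\ldots,v_k$ as in the lemma, consider the programme
$$\sigma_1^2u,\ v_1,\ \ldots,\ v_k,\ 1.$$
Let $w^*$ be its standard word with $\eta=(-,+)$, with $\epsilon_1=(1,1,1)$, and with all other $\epsilon_s=(0,0,0)$, for any $N$ satisfying \eqref{eqn:N}.

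\begin{prop}\label{prp:reduction}
The word $\widehat{w^*}$ fails to be minimal in $B_{n_0}$ if and only if $u$ is the product of a subsequence of $v_1,\ldots,v_k$.
\end{prop}
\begin{proof}
By \eqref{eqn:threads}, $b^*=\sigma_1^{-1}\sigma_4\sigma_1^2uZ=\sigma_1\sigma_4uZ$.

Suppose that a subsequence has product $u$. Let $\epsilon'$ be $(1,1,1)$ on the corresponding acts and $(0,0,0)$ on the others. Then $b(+,\epsilon')=b^*$. By Lemma \ref{lem:samebraid}, $w(+,\epsilon')$ represents the same braid as $w^*$. The word $b(+,\epsilon')$ is positive, while $b^*$ has one negative letter, so $\|w(+,\epsilon')\|=\|w^*\|-2$ by \eqref{eqn:weight}. Lemma \ref{lem:weights} shows that $\widehat{w^*}$ is not minimal.

Conversely, suppose that $\widehat{w^*}$ is not minimal, and let $\epsilon'$ be given by Lemma \ref{lem:weights} and Theorem \ref{thm:core}. We have
$$e(b(+,\epsilon'))-e(b^*)=\sum_se(g_s(\epsilon'_s)).$$
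By \eqref{eqn:choices} every summand is non-negative. So $b(+,\epsilon')=b^*$, and every summand vanishes. This forces $\epsilon'_1=(0,0,0)$, and every other $\epsilon'_s$ to be $(0,0,0)$ or $(1,1,1)$. Now \eqref{eqn:threads} expresses $u$ as the product of a subsequence.
\end{proof}

\begin{theo}
For every $n\geq n_0$, the set of minimal words of $B_n$ is co-NP-complete.
\end{theo}
\begin{proof}
A shorter word certifies non-minimality, and can be checked in polynomial time by \cite{epstein}, Chapter 9. For hardness, apply Lemma \ref{lem:subset} and Proposition \ref{prp:reduction}. The number of episodes is linear in the total length of the input, and $N$ may be taken linear too. So $\widehat{w^*}$ has quadratic length, and is written down in polynomial time.
\end{proof}

In particular it is NP-complete to decide, given a braid in $B_n$ and an integer $k$, whether the braid has a word of length at most $k$.

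\section{The language of minimal words}

\begin{theo}
For every $n\geq n_0$, the minimal words of $B_n$ do not form a regular language.
\end{theo}
\begin{proof}
Fix a non-trivial $z\in F_0^3$ and a positive integer $M$. For $1\leq a,b\leq M$ apply Proposition \ref{prp:reduction} with $u=z^a$, $k=1$ and $v_1=z^b$, using one value of $N$ which is large enough for all these instances. The resulting word has the form $P_aQ_b$. Here $P_a$ comes from the first act and depends only on $a$, while $Q_b$ comes from the other two acts and depends only on $b$. It is minimal if and only if $a\neq b$.

So a deterministic automaton recognising minimal words must be in distinct states after reading $P_1,\ldots,P_M$. As $M$ is arbitrary, it cannot be finite.
\end{proof}

\section{Stallings' conjecture}

\begin{theo}
For every $n\geq n_0$ there is a minimal word $w\sigma_i$ in $B_n$ such that $w\sigma_i\sigma_i$ is not minimal.
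\end{theo}
\begin{proof}
Take the programme $\sigma_1^2\sigma_4^{-2},\ 1$. Let $w_+$ be the standard word with $\eta=(+,-)$ and $\epsilon_1=(0,0,0)$. Let $w_-$ be the one with $\eta=(-,+)$ and $\epsilon_1=(1,1,1)$, for the same $N$. By \eqref{eqn:threads}, in both cases the braid of the threads is
$$b^*=\sigma_1\sigma_4^{-1}Z.$$
So $w_+$ and $w_-$ represent the same braid, by Lemma \ref{lem:samebraid}.

By \eqref{eqn:choices}, $e(g_1(\epsilon'_1))\geq0$ for every selection $\epsilon'$. Hence $e(b(+,\epsilon'))\geq e(b^*)+2$, and neither alternative of Theorem \ref{thm:core} can hold. Therefore $\widehat{w_+}$ and $\widehat{w_-}$ are both minimal, and have the same length.

The two words agree up to the first crossing between threads, where they have opposite signs. As threads have weight $1$, we may write
$$\widehat{w_+}=v\,\sigma_i\,x,\qquad \widehat{w_-}=v\,\sigma_i^{-1}\,y,$$
with $x$ and $y$ of equal length. The word $\sigma_ix$ is minimal, being a subword of a minimal word. But $\sigma_i\sigma_ix$ represents the same braid as the shorter word $y$. Reversing words preserves minimality, so we may take $w$ to be the reverse of $x$.
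\end{proof}

\end{document}
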